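\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mls}{\mathscr}
\newcommand{\mc}{\mathcal}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GW}{GW}

\begin{document}

\title{The stable mod $p$ cohomology of $\mls A_g$ in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
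We compute the \'etale cohomology with coefficients in $\Z/(p^n)$ of the moduli stack of principally polarized abelian varieties of large dimension in characteristic $p$. For odd $p$ it is the cohomology of the self-dual part of the algebraic $K$-theory of $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mls A_g$ be the stack over $\Z$ of principally polarized abelian varieties of dimension $g$, so that $\mls A_1=\mls M_{1,1}$, and fix an algebraically closed field $k$ of characteristic $p>0$. When Fulton and Olsson \cite{FO} extended Mumford's calculation of the Picard group of $\mls M_{1,1}$ to general bases, the behavior over nonreduced bases came down to the group $H^1(\mls M_{1,1,k},\mls O)$. Later work in this direction, such as \cite{AM, BI, FV}, concerns Picard and Brauer groups, that is, cohomology in degrees $1$ and $2$. Here we treat all degrees $i$, and determine the \'etale cohomology $H^i(\mls A_{g,k},\Z/(p^n))$ for $g$ large relative to $i$. For $n=1$ this is the part of $H^i(\mls A_{g,k},\mls O)$ fixed by Frobenius.

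With finite coefficients of order prime to $p$, the compactifications of \cite{FC} show that $\mls A_{g,k}$ has the cohomology of $\Sp_{2g}(\Z)$. For large $g$ the latter is described by theorems of Borel, Charney and Karoubi \cite{Borel, Charney, Karoubi}, and the Galois action on the corresponding homotopy groups was found by Feng, Galatius and Venkatesh \cite{FGV}. With coefficients in $\Z/(p^n)$ the special and generic fibers have different cohomology. Fontaine--Laffaille theory relates the two in degrees $i<p-1$, but for a given prime this reaches only finitely many degrees.

Recall that duality of projective modules defines an involution of the $K$-theory spectrum $K(\Z)$. Let $K(\Z)^+$ be the summand of $K(\Z)[1/2]$ on which it acts trivially, and let
\begin{equation}
\mc K=\Omega^\infty_0K(\Z)^+
\end{equation}
be the identity component of the associated infinite loop space. Its homotopy groups are known by the theorems of Rost--Voevodsky and Mazur--Wiles (see \cite[\S\S1--3]{FGV} and \cite[VI.10]{Weibel}). They vanish in degrees congruent to $0$ or $1$ modulo $4$, and for $j\geq 1$
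\begin{equation}\label{homotopy}
\pi_{4j-2}(\mc K)=K_{4j-2}(\Z)[1/2],\qquad \pi_{4j-1}(\mc K)=K_{4j-1}(\Z)[1/2].
\end{equation}
These two groups are finite. Their orders are the odd parts of the numerator and the denominator, respectively, of $\zeta(1-2j)=-B_{2j}/2j$.

Fix a supersingular elliptic curve $E$ over $k$.

\begin{thm}\label{thm1} Let $n\geq 1$, $i\geq 0$ and $g\geq 3i+4$.
\begin{enumerate}
\item[(i)] Pullback along $A\mapsto A\times E$ is an isomorphism
$$H^i(\mls A_{g+1,k},\Z/(p^n))\rightarrow H^i(\mls A_{g,k},\Z/(p^n)).$$
\item[(ii)] If $p$ is odd there is an isomorphism, compatible with cup products,
$$H^i(\mls A_{g,k},\Z/(p^n))\simeq H^i(\mc K,\Z/(p^n)).$$
\end{enumerate}
\end{thm}

For a regular odd prime set $d(p)=2p-3$. For an irregular prime set $d(p)=4j-2$, where $j$ is minimal such that $p$ divides the numerator of $\zeta(1-2j)$.

\begin{cor}\label{cor1} Let $p$ be odd and $g\geq 3i+4$.
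\begin{enumerate}
\item[(i)] The group $H^i(\mls A_{g,k},\F_p)$ is zero for $0<i<d(p)$ and nonzero for $i=d(p)$. In particular, for $g\geq 6p$ it vanishes for all $0<i<2p-3$ if and only if $p$ is regular.
\item[(ii)] If $p$ is regular, its dimension is the coefficient of $t^i$ in
$$\prod_{j\geq 1}\frac{1+t^{2j(p-1)-1}}{1-t^{2j(p-1)}}.$$
\item[(iii)] The space $H^i(\mls A_{g,k},\mls O)$ is finite dimensional, and its largest subspace on which Frobenius is bijective is isomorphic to $H^i(\mc K,k)$.
\end{enumerate}
\end{cor}

\begin{rem} For example, $H^{22}(\mls A_{g,k},\mls O)\neq 0$ in characteristic $691$ for all $g\geq 70$. Unlike the classes found in \cite{FO}, this one is not explained by wild automorphisms, since $\mls A_{g,k}$ is tame for $g<345$.

At an odd prime $p$, the $p$-completion of $B\Sp_\infty(\Z)$ has the $p$-parts of the groups \ref{homotopy} as homotopy, together with one copy of $\Z_p$ in each degree $4j-2$, detected by the Hodge bundle \cite[\S1.2]{FGV}. So the answer in characteristic $p$ is obtained from the one in characteristic $0$ by deleting these copies of $\Z_p$.
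\end{rem}

The geometric part of the proof works for every prime and every level. Let $O=\End(E)$, a maximal order in the quaternion algebra ramified at $p$ and $\infty$, and put
$$\Gamma_g=\{\gamma\in \GL_g(O[1/p]) \mid {}^t\bar\gamma\,\gamma=1\}.$$
For $N$ prime to $p$, let $\Gamma_g(N)$ be the principal congruence subgroup, and let $\mls A_{g,N,k}$ be the moduli stack with full symplectic level $N$ structure.

\begin{thm}\label{thm2} For $g\geq 3$ and $N\geq 1$ prime to $p$ there is a ring homomorphism
$$H^*(\mls A_{g,N,k},\Z/(p^n))\rightarrow H^*(\Gamma_g(N),\Z/(p^n))$$
which is bijective in degrees less than $\lfloor g/2\rfloor$ and injective in degree $\lfloor g/2\rfloor$. It is compatible with $A\mapsto A\times E$ and $\Gamma_g\subset\Gamma_{g+1}$.
\end{thm}

\begin{rem} For $p=2$ we identify the stable cohomology only in terms of hermitian $K$-theory (see \ref{fiber}). We do not determine the part of $H^i(\mls A_{g,k},\mls O)$ on which Frobenius is nilpotent.
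\end{rem}

\begin{pg}{\bf Earlier work used in the proofs.}
The degree $0$ prototype of \ref{thm2} is the proof that $\mls A_{g,k}$ is connected by means of the Ekedahl--Oort strata \cite{Oort}. We use the affineness of these strata, proved by Boxer and by Goldring and Koskivirta \cite{Boxer, GK}, and the description of the supersingular ones by Harashita and Hoeve \cite{Harashita, Hoeve}. The passage from cohomological dimension to nilpotence of Frobenius goes back to Hartshorne and Speiser \cite{HSp}, and the use of a building to organize a supersingular locus to Vollaard and Wedhorn \cite{VW}. Homological stability for groups like $\Gamma_g$ is due to Collinet \cite{Collinet}, following Vogtmann \cite{Vogtmann}; we include a short proof to get an explicit range. The closest precedent we know for section \ref{section6} is the comparison of the discrete groups $O(n)$ and $O^1(1,n)$ by B\"okstedt, Brun and Dupont \cite{BBD}.
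\end{pg}

\section{Hermitian lattices}

\begin{pg}\label{conventions}
Put $R=O[1/p]$ and $D=O\otimes\Q$, so that $D\otimes\RR=\HH$. Note that $R$ is dense in $\HH$. A \emph{lattice} is a finitely generated projective right $R$-module $M$ with a hermitian form $\langle\ ,\ \rangle:M\times M\to R$ which is nondegenerate on $M_\Q$. If $M_\RR$ has signature $(a,b)$ over $\HH$ we call $b$ the \emph{index} of $M$. We write $R^{a,b}$ for the diagonal lattice with $a$ entries $1$ and $b$ entries $-1$, and $R^g$ for $R^{g,0}$. Thus $\Gamma_g$ is the unitary group $U(R^g)$. An isometric embedding is \emph{primitive} if its cokernel is torsion free, or equivalently if it splits as a map of modules. A \emph{unit vector} is a vector $v$ with $\langle v,v\rangle=1$.

We use three standard facts.
\begin{enumerate}
\item[(a)] Nondegenerate hermitian spaces over $D$ are classified by their signature and satisfy Witt's extension theorem.
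\item[(b)] For $\ell\neq p$ we have $R_\ell\simeq M_2(\Z_\ell)$, and Morita equivalence identifies hermitian forms of rank $m$ over $R_\ell$ with alternating forms of rank $2m$ over $\Z_\ell$. So there is one unimodular form of each rank. Any isometry between two of its direct summands extends to an automorphism, by Witt's theorem over $\F_\ell$ and successive approximation.
\item[(c)] If $V$ is a nondegenerate hermitian space over $D$ of dimension at least $2$, then $U(V)$ is simply connected and isotropic at $p$. By strong approximation \cite[Theorem 7.12]{PR}, its rational points are dense in its points over the finite adeles away from $p$.
\end{enumerate}
For a lattice $M$, let $u(M)$ be the largest integer $u$ such that, for every $\ell\neq p$, the alternating form attached to $M_\ell$ has rank at least $2u$ modulo $\ell$. Passing from $M$ to $M\cap v^\perp$ lowers $u$ by at most $2$, and by exactly $1$ if $v$ is a unit vector of $M$.
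\end{pg}

\begin{lem}\label{witt}
\begin{enumerate}
\item[(i)] A unimodular lattice of signature $(a,b)$ with $a+b\geq 2$ is isometric to $R^{a,b}$.
\item[(ii)] A lattice $M$ of index $h$ embeds primitively in $R^{a,h}$ for some $a$.
\item[(iii)] If $a+b\geq \operatorname{rank}M+2$, any two primitive embeddings $j,j':M\to R^{a,b}$ differ by an element of $U(R^{a,b})$.
\item[(iv)] A positive definite lattice $M$ with $u(M)\geq 2$ contains a unit vector.
\item[(v)] For $g\geq2$ and $N$ prime to $p$, the action on $E[N]^g$ gives a surjection $\Gamma_g\to\Sp_{2g}(\Z/(N))$.
\end{enumerate}
\end{lem}
\begin{proof}
Statements (i) and (v) follow at once from (a), (b) and (c).

For (ii), let $m$ be the rank of $M$ and put $V=M_\Q\perp D^m$, with $D^m$ positive definite. Any alternating form on a free $\Z_\ell$-module $P$ extends to a unimodular one on $P\oplus P^\vee$. By Witt's theorem over $\Q_\ell$, each $V_\ell$ therefore contains a unimodular $R_\ell$-lattice having $M_\ell$ as a direct summand. For almost all $\ell$ we can take $M_\ell\perp R_\ell^m$. These local lattices define a unimodular lattice in $V$, to which we apply (i).

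For (iii), choose $\gamma\in U(D^{a,b})$ and $\gamma_\ell\in U(R_\ell^{a,b})$ carrying $j$ to $j'$. Then $(\gamma^{-1}\gamma_\ell)_\ell$ is an adelic point of the unitary group of $j(M_\Q)^\perp$. By (c) this group has a rational point $\delta$ such that $\gamma\delta$ is integral at all $\ell\neq p$, and $\gamma\delta j=j'$.

For (iv), take a unit vector $v\in M_\Q$. Each $M_\ell$ contains a unit vector, so there are isometries $\gamma_\ell$ of $M_{\Q_\ell}$, almost all trivial, with $\gamma_\ell v\in M_\ell$. A rational isometry close to $(\gamma_\ell)_\ell$ moves $v$ into $M$.
\end{proof}

\section{Reduction to the supersingular locus}

\begin{pg}\label{inputs}
Write $\Lambda=\Z/(p^n)$. Fix $g\geq 3$ and $N\geq 3$ prime to $p$, and put
$$X=\mls A_{g,N,k},\qquad d=\dim X=g(g+1)/2,\qquad c=\lfloor g/2\rfloor.$$
Let $X^*$ be the minimal compactification, and let $\pi:\overline X\to X^*$ be a smooth projective toroidal compactification \cite{FC}. The following results hold for every $p$.
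\begin{enumerate}
\item[(a)] The Ekedahl--Oort strata $X_\varphi$ of $X$ are indexed by the functions $\varphi$ on $\{0,\dots,g\}$ with $\varphi(0)=0$ and $\varphi(i+1)-\varphi(i)\in\{0,1\}$. The dimension of $X_\varphi$ is $|\varphi|=\sum_i\varphi(i)$ \cite{Oort}. The strata extend to a partition of $X^*$ into \emph{affine} locally closed subschemes $X^*_\varphi$, and any other stratum $X^*_\psi$ meeting the closure of $X^*_\varphi$ has $|\psi|<|\varphi|$ (\cite[\S\S1.5--1.6]{Boxer}, \cite{GK}). The strata with $\varphi(1)=0$, which are those of $p$-rank $0$, do not meet the boundary.
\item[(b)] We have $R^j\pi_*\omega_{\overline X}=0$ for $j>0$. This is the relative vanishing theorem for subcanonical extensions (\cite{AIP, HLTT}, \cite[Theorem 3.9]{Lan}), applied to the canonical bundle.
\item[(c)] The restriction $H^i(\overline X,\mls O)\to H^i(X,\mls O)$ is bijective for $i<g-1$ and injective for $i=g-1$. This is Lan's higher Koecher principle \cite[Theorem 2.5]{Lan}.
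\end{enumerate}
Let $Z\subset X$ be the reduced union of the strata with $\varphi(g-c)=0$. By Harashita's theorem, recalled in \ref{families} below, $Z$ is the image of a projective scheme. It is therefore closed in both $X^*$ and $\overline X$. Every other stratum has $\varphi(i)\geq 1$ for $g-c\leq i\leq g$, and hence
\begin{equation}\label{big}
|\varphi|\geq c+1.
\end{equation}

We call a map of complexes an \emph{$m$-isomorphism} if its cone has no cohomology in degrees less than $m$. Equivalently, it is bijective on $H^i$ for $i<m$ and injective on $H^m$.
\end{pg}

\begin{lem}[compare \cite{RV}]\label{cd}
Let $W$ be a separated noetherian scheme with closed subsets $\emptyset=W_0\subset\dots\subset W_s=W$ such that each $W_j-W_{j-1}$ is affine. Then $H^i(W,\mls F)=0$ for $i\geq s$ and every quasi-coherent $\mls F$.
\end{lem}
\begin{proof}
Let $\iota$ be the inclusion of $W-W_{s-1}$, which is an affine morphism. The sheaf $\iota_*\iota^*\mls F$ has no higher cohomology. The kernel and cokernel of $\mls F\to\iota_*\iota^*\mls F$ are unions of coherent sheaves on thickenings of $W_{s-1}$, so by induction their cohomology vanishes in degrees $\geq s-1$. The lemma follows.
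\end{proof}

\begin{prop}\label{lefschetz} The restriction $R\Gamma(X,\Lambda)\to R\Gamma(Z,\Lambda)$ is a $c$-isomorphism.
\end{prop}
\begin{proof}
By d\'evissage we may assume $\Lambda=\F_p$. Filter $X^*-Z$ by the value of $|\varphi|$. By (a) and \ref{big} this filtration has $d-c$ layers, all affine. From \ref{cd} and (b) we get
$$H^j(\overline X-Z,\omega_{\overline X})=H^j(X^*-Z,\pi_*\omega_{\overline X})=0\qquad(j\geq d-c).$$
Let $\mls I\subset\mls O_{\overline X}$ be the ideal of $Z$. Deligne's formula \cite[Appendix]{RD} and Serre duality give
$$H^j(\overline X-Z,\omega_{\overline X})=\varinjlim_m\operatorname{Ext}^j(\mls I^m,\omega_{\overline X})=\varinjlim_m H^{d-j}(\overline X,\mls I^m)^\vee.$$
So for $i\leq c$ and large $m$ the map $H^i(\overline X,\mls I^m)\to H^i(\overline X,\mls I)$ is zero. The $e$-th power of the Frobenius $F:\mls I\to\mls I$ factors through $\mls I^{p^e}$. Hence $F$ is nilpotent, and $F-1$ is bijective, on $H^i(\overline X,\mls I)$ for $i\leq c$.

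Let $\iota$ be the inclusion of $\overline X-Z$. The Artin--Schreier sequence
$$0\to \iota_!\F_p\to\mls I\xrightarrow{F-1}\mls I\to 0$$
now shows that $H^i(\overline X,\iota_!\F_p)=0$ for $i\leq c$. That is, $R\Gamma(\overline X,\F_p)\to R\Gamma(Z,\F_p)$ is a $c$-isomorphism. By (c) and the Artin--Schreier sequence for $\mls O$, the map $R\Gamma(\overline X,\F_p)\to R\Gamma(X,\F_p)$ is a $(g-1)$-isomorphism. Since $g-1>c$, the proposition follows.
\end{proof}

\section{Proof of \ref{thm2}}

\begin{pg}\label{families}
Let $\fp\subset O$ be the two-sided maximal ideal above $p$, so that $E[\fp]\simeq\alpha_p$. A \emph{vertex lattice} is a finitely generated $O$-submodule $L\subset R^g$ with $L[1/p]=R^g$ and
$$L^\vee\fp\subset L\subset L^\vee,$$
where $L^\vee=\{x\in D^g\mid\langle L,x\rangle\subset O\}$. Let $\mc V$ be the set of vertex lattices, ordered by inclusion.

For $L\in\mc V$ the abelian variety $L\otimes_OE$ is isomorphic to $E^g$, and the hermitian form defines a polarization $\mu_L:L\otimes_OE\to L^\vee\otimes_OE$. Its kernel is $\alpha_p^{2t}$ for some $t\leq c$. By \ref{witt} (i), every polarization of $E^g$ with such a kernel arises in this way. Let $Y_L$ be the scheme classifying isogenies
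$$f:L\otimes_OE\to A,\qquad f^*\theta=\mu_L,$$
to principally polarized abelian schemes $(A,\theta)$. It is the Grassmannian of Lagrangian subspaces of a symplectic space of dimension $2t$ \cite[\S3.2]{Hoeve}. Since $H^i(Y_L,\mls O)=0$ for $i>0$, the Artin--Schreier sequence gives
\begin{equation}\label{acyclic}
R\Gamma(Y_L,\Lambda)=\Lambda.
\end{equation}
Harashita's theorem (\cite{Harashita}; see also \cite[Theorem 1.1]{Hoeve}) says that a principally polarized abelian variety satisfies $\varphi(g-c)=0$ if and only if it occurs in one of the families $Y_L$.
\end{pg}

\begin{lem}\label{building} The nerve of $\mc V$ is contractible.
\end{lem}
\begin{proof}
A vertex lattice is determined by its completion at $p$, so we may work with $O_p$-lattices in $D_p^g$. The simplices of the Bruhat--Tits building of $\mathrm{PGL}_g(D_p)$ are the nonempty chains of such lattices stable under $L\mapsto L\fp^{\pm1}$. Duality is an isometric involution of this building. Its fixed set is nonempty and convex, hence contractible.

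The fixed set is a simplicial complex whose simplices are the chains which are also stable under duality. Duality and multiplication by $\fp$ generate an infinite dihedral group acting on such a chain, and each orbit contains exactly one vertex lattice. Conversely, a chain $L_0\supset\dots\supset L_r$ of vertex lattices generates a stable chain, since
$$L_r^\vee\fp\subset L_r\subset\dots\subset L_0\subset L_0^\vee\subset\dots\subset L_r^\vee.$$
The fixed set is therefore the order complex of $\mc V$.
\end{proof}

\begin{pg}
Let $\mc V_\bullet$ be the nerve of $\mc V$. An inclusion $L'\subset L$ gives a map $Y_L\to Y_{L'}$ by composition of isogenies. We obtain a simplicial scheme over $\mc V_\bullet$,
$$\widetilde Y_r=\coprod_{L_0\supseteq\dots\supseteq L_r}Y_{L_0},$$
on which $\Gamma_g$ acts. View level structures as symplectic isomorphisms $E[N]^g\to A[N]$. Since $(L\otimes_OE)[N]=E[N]^g$, each isogeny $f$ equips its target with a level structure. This defines an augmentation $\widetilde Y_\bullet\to Z$, equivariant for $\Gamma_g\to\Sp_{2g}(\Z/(N))$.

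The stabilizer of a vertex lattice is finite, and $\Gamma_g(N)$ is torsion free because $N\geq 3$. So $\Gamma_g(N)$ acts freely on each $\mc V_r$. There are finitely many orbits, by finiteness of class numbers and because a vertex lattice contains only finitely many others. Dividing by $\Gamma_g(N)$, we get a diagram
\begin{equation}\label{diagram}
X\supset Z\xleftarrow{\ a\ }Y_\bullet\longrightarrow\Gamma_g(N)\backslash\mc V_\bullet
\end{equation}
with each $Y_r$ projective. By \ref{witt} (v), the group $\Sp_{2g}(\Z/(N))$ acts on the whole diagram.
\end{pg}

\begin{lem}\label{descent} The map $R\Gamma(Z,\Lambda)\to R\Gamma(Y_\bullet,\Lambda)$ is an isomorphism.
\end{lem}
\begin{proof}
Let $z\in Z(k)$ have underlying polarized variety $(A,\theta)$. Put $H=\Hom(E,A)$, with the positive definite hermitian form $\langle x,y\rangle=x^\vee\theta y\in O$. As $A$ is supersingular, $H\otimes\Z_\ell=\Hom(T_\ell E,T_\ell A)$ for $\ell\neq p$. Thus $H[1/p]$ is unimodular of rank $g$. By \ref{witt} (i) and (v), the isometries $\iota:R^g\to H[1/p]$ inducing the level structure of $z$ form a torsor under $\Gamma_g(N)$.

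An isogeny $f:L\otimes_OE\to A$ with $f^*\theta=\mu_L$ is the same as an isometric embedding $L\to H$. So a point of $\widetilde Y_r$ above $z$ consists of a chain $L_0\supseteq\dots\supseteq L_r$ and an isometry $\iota$ as above with $\iota(L_0)\subset H$. If we use one such isometry to identify $H[1/p]$ with $R^g$, the fiber of $Y_\bullet(k)$ over $z$ becomes the nerve of
$$\mc V_z=\{L\in\mc V\mid L\subset H\}.$$
This set is nonempty by Harashita's theorem. For $L\in\mc V_z$ we have $L\subset H\subset H^\vee\subset L^\vee$, so $H$ is itself a vertex lattice. Hence $\mc V_z$ is finite and has a largest element, and its nerve is contractible.

Each $a_r:Y_r\to Z$ is proper with finite fibers, hence finite. Therefore $R\Gamma(Y_\bullet,\Lambda)$ is the hypercohomology of the complex $a_{0*}\Lambda\to a_{1*}\Lambda\to\cdots$ on $Z$. Its stalk at $z$ is the cochain complex of the nerve of $\mc V_z$, so this complex is a resolution of $\Lambda$.
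\end{proof}

\begin{pg}
By \ref{acyclic} and \ref{building}, the right arrow of \ref{diagram} identifies $R\Gamma(Y_\bullet,\Lambda)$ with the group cohomology of $\Gamma_g(N)$. Together with \ref{lefschetz} and \ref{descent}, this gives the homomorphism of \ref{thm2} for $N\geq 3$, and shows that it comes from a $c$-isomorphism.

For general $N$, choose a multiple $N'\geq3$ prime to $p$. Take the cohomology of \ref{diagram} at level $N'$, equivariantly for the finite group $\Gamma_g(N)/\Gamma_g(N')$. The two ends give the cohomology of $\mls A_{g,N,k}$ and of $\Gamma_g(N)$, and derived invariants preserve $c$-isomorphisms.

All maps involved are pullbacks, so they respect cup products. Finally, $A\mapsto A\times E$ and $L\mapsto L\perp O$ define a morphism from the diagram \ref{diagram} for $g$ to the one for $g+1$. This proves \ref{thm2}. \qed
\end{pg}

\section{Homological stability}

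For a positive definite lattice $M$, let $W(M)$ be the semisimplicial set whose $r$-simplices are the orthonormal sequences of length $r+1$ in $M$.

\begin{lem}\label{frames} If $a\geq-1$ and $u(M)\geq 3a+5$, then $\widetilde H_a(W(M))=0$.
\end{lem}
\begin{proof}
For $a=-1$ this is \ref{witt} (iv), and we proceed by induction. For $-1\leq i\leq a+1$ and $j\geq0$, let $C_{i,j}$ be the free abelian group on the tuples $(\sigma;v_0,\dots,v_j)$. Here $\sigma$ is an orthonormal sequence of length $i+1$, and the $v_m$ are arbitrary unit vectors orthogonal to $\sigma$. Deleting entries makes $C_{\bullet,\bullet}$ a double complex.

For fixed $\sigma$ the set of unit vectors in $\sigma^\perp$ is nonempty, by \ref{witt} (iv), so the complex in the $j$-direction is a resolution of $\Z$. The total complex therefore has homology $\widetilde H_a(W(M))$ in degree $a$. Taking homology in the $i$-direction first gives, for $i\leq a$, the terms
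$$\bigoplus_{(v_0,\dots,v_j)}\widetilde H_i\bigl(W(M\cap v_0^\perp\cap\dots\cap v_j^\perp)\bigr).$$
If $i+j=a$ and $j\geq1$, the lattice here has $u\geq(3a+5)-1-2j\geq 3i+5$, and the term vanishes by induction. So $\widetilde H_a(W(M))$ is generated by the images of the groups $\widetilde H_a(W(M\cap v^\perp))$ for unit vectors $v$. These images are zero, since adjoining $v$ gives a cone.
\end{proof}

\begin{prop}\label{stability} The map $H_i(\Gamma_{g-1},\Z)\to H_i(\Gamma_g,\Z)$ is bijective for $g\geq 3i+5$.
\end{prop}
\begin{proof}
Let $C_m$ be the free abelian group on the orthonormal sequences of length $m\geq 0$ in $R^g$. By \ref{frames} the complex $C_\bullet$ is exact in degrees $m\leq i+1$. So the spectral sequence $E^1_{m,q}=H_q(\Gamma_g,C_m)$ converges to zero in total degrees $\leq i+1$.

For $m\leq g-2$, and in particular for $m\leq i+3$, the action on sequences of length $m$ is transitive by \ref{witt} (i). Thus $E^1_{m,q}=H_q(\Gamma_{g-m})$. The $m$ face maps differ by permutation matrices centralizing $\Gamma_{g-m}$. Hence $d^1:E^1_{m,q}\to E^1_{m-1,q}$ is the stabilization map for odd $m$ and zero for even $m$.

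If $q<i$ and $m+q\leq i+2$, then $g-m\geq 2i+3+q\geq 3q+5$, so $E^2_{m,q}=0$ by induction on $i$. It follows that $E^2_{0,i}$ and $E^2_{1,i}$ survive to $E^\infty$ and therefore vanish. They are the cokernel and kernel of the map in question.
\end{proof}

\section{Comparison with indefinite forms}\label{section6}

\begin{pg}\label{homogeneous}
Put $\Gamma_\infty=\bigcup_g\Gamma_g$. Positive definite lattices are not cofinal among unimodular lattices, so hermitian $K$-theory does not directly compute the homology of $\Gamma_\infty$. We will show that adding $h$ negative directions changes the classifying space, up to homology, only by the topological classifying space of rank $h$ quaternionic bundles.

Fix $h\geq1$, and put $R^{\infty,h}=\bigcup_aR^{a,h}$ and $G=G_h=\bigcup_aU(R^{a,h})$. Call a finitely generated submodule $M\subset R^{\infty,h}$ \emph{admissible} if the quotient is torsion free and $M_\Q$ contains a negative definite subspace of dimension $h$. The orthogonal complement of such a subspace is positive definite, so $M$ is a lattice of index $h$. By \ref{witt} (ii) and (iii), every lattice of index $h$ is isometric to an admissible submodule, and every isometry between admissible submodules extends to an element of $G$.

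Let $G(M)\subset G$ be the subgroup fixing $M$ pointwise. For example, $G(R^{0,h})=\Gamma_\infty$. Homology in this section has integer coefficients.
\end{pg}

\begin{prop}\label{stabilizers} For admissible $M\subset M'$, the inclusion $G(M')\subset G(M)$ is an isomorphism on homology.
\end{prop}
\begin{proof}
Write $M'=M\oplus Q$ as modules. We begin with a gluing construction. Let $M_1=M\oplus Q_1$ be any lattice of index $h$ containing $M$ primitively. A sesquilinear pairing $b:Q\times Q_1\to R$ determines a hermitian form on $M\oplus Q\oplus Q_1$ extending those of $M'$ and $M_1$. Consider the $D$-valued pairing
$$b_0(x,y)=\langle x_M,y_M\rangle,$$
where the subscript denotes orthogonal projection to $M_\Q$. For $b=b_0$, the orthogonal complement of $M_\Q$ is the orthogonal sum of its complements in $M'_\Q$ and $M_{1,\Q}$, so it is positive definite. Hence every $b$ close enough to $b_0$ gives a lattice of index $h$. Such $b$ exist because $\Z[1/p]$ is dense in $\RR$.

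Let $J_r$ be the set of tuples $(j_0,\dots,j_r)$ of isometric embeddings $M'\to R^{\infty,h}$, each the identity on $M$, for which the induced map $M\oplus Q^{r+1}\to R^{\infty,h}$ is a split injection. These form a semisimplicial set $J_\bullet$ with an action of $G(M)$. By \ref{homogeneous}, the set of orbits $T_r$ is the set of lattice structures of index $h$ on $M\oplus Q^{r+1}$ which restrict to that of $M'$ on each copy of $M\oplus Q$. The stabilizer of a tuple of type $t\in T_r$ is $G(M_t)$, where $M_t$ is the admissible submodule it spans.

\emph{Both $J_\bullet$ and $T_\bullet$ are acyclic.} Given finitely many simplices of $J_\bullet$, choose an admissible $M_1$ containing all their images. Glue $M'$ to $M_1$ as above, and embed the result primitively in $R^{\infty,h}$ by a map which is the identity on $M_1$. The new copy of $M'$ is a cone point for the given simplices. Given finitely many simplices of $T_\bullet$, choose a single $b:Q\times Q\to R$ very close to $b_0$. Adjoin to each simplex a new first copy of $Q$, paired with each old copy by $b$. This commutes with the face maps and again defines a cone.

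We therefore have a spectral sequence
$$E^1_{r,q}=\bigoplus_{t\in T_r}H_q(G(M_t))\Longrightarrow H_{r+q}(G(M)).$$
Assume by induction that the proposition holds in degrees $q<i$ for all admissible pairs. The rows $q<i$ are then the chain complex of $T_\bullet$ with constant coefficients $H_q(G(M))$, so $E^2_{r,q}=0$ for $r>0$ and $q<i$. As $T_0$ is a point, we get an exact sequence
$$\bigoplus_{t\in T_1}H_i(G(M_t))\xrightarrow{d^1}H_i(G(M'))\to H_i(G(M))\to0.$$
This proves surjectivity in degree $i$, for all admissible pairs.

It remains to see that $d^1=0$. Represent $t\in T_1$ by $(j,\gamma j)$, where $j$ is the inclusion and $\gamma\in G(M)$. On $H_i(G(M_t))$, the map $d^1$ is the difference of the maps induced by $x\mapsto\gamma^{-1}x\gamma$ and $x\mapsto x$. Choose $a$ with $M_t\subset R^{a,h}$ and $\gamma\in U(R^{a,h})$. The two homomorphisms agree on $G(R^{a,h})$, and we have just shown that $H_i(G(R^{a,h}))\to H_i(G(M_t))$ is surjective.
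\end{proof}

\begin{pg}
For linear maps $v,w:\HH^h\to R^{\infty,h}\otimes\RR$, write $v^*w$ for the $h\times h$ matrix of inner products. A \emph{frame} is a map $v$ with $v^*v$ negative definite. It is \emph{integral} if it carries $R^h$ into $R^{\infty,h}$. Let $\mc F$ be the space of frames, with the direct limit topology.

For a finite set $\sigma=\{v_0,\dots,v_r\}$ of integral frames, let $P_\sigma$ be the $D$-span of the images of the differences $v_i-v_j$. Let $\Sigma$ be the simplicial complex formed by the sets $\sigma$ for which $P_\sigma$ is positive definite. For real $t_i\geq 0$ with $\sum t_i=1$ we have
\begin{equation}\label{convex}
\Bigl(\sum t_iv_i\Bigr)^*\Bigl(\sum t_iv_i\Bigr)=\sum t_i\,v_i^*v_i-\sum_{i<j}t_it_j\,(v_i-v_j)^*(v_i-v_j).
\end{equation}
So linear interpolation defines a $G$-equivariant map $|\Sigma|\to\mc F$.
\end{pg}

\begin{lem}\label{approx} The map $|\Sigma|\to\mc F$ is a weak homotopy equivalence.
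\end{lem}
\begin{proof}
Let $B$ be a triangulated ball of dimension $m\geq0$, let $f_0:\partial B\to\Sigma$ be simplicial, and let $\phi:B\to\mc F$ be a continuous extension of the linear interpolation of $f_0$. We must show that $(\phi,f_0)$ is trivial in relative homotopy. All frames involved take values in some $R^{a,h}\otimes\RR$.

Use the standard Euclidean norm on $R^{\infty,h}\otimes\RR$ and the operator norm on frames. By compactness there is a positive $\eta\in\Z[1/p]$ such that every linear map within $2\eta$ of $\phi(B)$ is a frame. Put $\delta=\eta/(4\sqrt{m+1})$, and subdivide $B$ so that $\phi$ maps each simplex to a set of diameter less than $\delta$. For each vertex $x$ of the subdivision choose $f(x):R^h\to R^{a,h}$ within $\delta$ of $\phi(x)$. If $x\in\partial B$ and $\tau$ is the smallest original simplex containing $x$, take $f(x)$ to be a convex combination of the vertices of $f_0(\tau)$ with coefficients in $\Z[1/p]$.

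Now perturb each vertex in its own positive direction. Choose maps $e_x:R^h\to R^{\infty,h}$ whose columns are standard basis vectors outside $R^{a,h}$, no basis vector being used twice, and put
$$f'(x)=f(x)+\eta e_x.$$
The linear interpolation $\phi'$ of $f'$ is within $2\delta+\eta<2\eta$ of $\phi$. So the straight line homotopy from $\phi$ to $\phi'$ stays in $\mc F$.

We check that $f'$ is a simplicial map to $\Sigma$. Let $\{x_0,\dots,x_r\}$ be a simplex. A vector in the span of the differences has the form $y=\sum f'(x_i)c_i$, with $c_i\in D^h$ and $\sum c_i=0$. Its component $y_0=\sum(f(x_i)-f(x_0))c_i$ in $D^{a,h}$ satisfies $\|y_0\|^2\leq9\delta^2(m+1)\sum\|c_i\|^2$. Hence
$$\langle y,y\rangle=\langle y_0,y_0\rangle+\eta^2\sum\|c_i\|^2\geq\tfrac{7}{16}\eta^2\sum\|c_i\|^2,$$
which is positive when $y\neq0$.

It remains to compare $f_0$ and $f'$ on $\partial B$. Let $V$ be the $\HH$-span of the columns of all the $e_x$. For an original simplex $\tau$ of $\partial B$, let $C_\tau$ be the set of frames $v+e$ with $v$ in the convex hull of $f_0(\tau)$ and $e\in\Hom(\HH^h,V)$. Differences of elements of $C_\tau$ take values in the positive definite space $(P_{f_0(\tau)})_\RR\perp V$. So $C_\tau$ is convex by \ref{convex}, and every finite set of integral frames in $C_\tau$ is a simplex of $\Sigma$. These simplices form a contractible subcomplex $\Sigma_\tau$, which contains both $f_0(\tau)$ and $f'(\tau)$.

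By induction on skeleta there is a homotopy from $f_0$ to $f'|_{\partial B}$ keeping each $\tau$ inside $\Sigma_\tau$. Since the $C_\tau$ are convex, its image in $\mc F$ is homotopic, relative to its ends, to the straight line homotopy. Thus $(\phi,f_0)$ is homotopic to $(\phi',f'|_{\partial B})$, which is trivial because $f'$ is defined on all of $B$.
\end{proof}

Let $S_\bullet$ be the simplicial set of tuples $(v_0,\dots,v_r)$, repetitions allowed, whose entries form a simplex of $\Sigma$. The natural map $|S_\bullet|\to|\Sigma|$ is $G$-equivariant and is a homotopy equivalence. The stabilizer of a tuple is $G(M)$, where the admissible submodule $M$ is the saturation of the span of the images of the $v_i$.

\begin{lem}\label{orbits} The simplicial set $G\backslash S_\bullet$ is contractible.
\end{lem}
\begin{proof}
By \ref{homogeneous}, an $r$-simplex is an isomorphism class of data $(M;v_0,\dots,v_r)$ of the following kind. The lattice $M$ has index $h$, the maps $v_i:R^h\to M$ have $v_i^*v_i$ negative definite and together span $M_\Q$, and their differences span a positive definite subspace $P$. A face is obtained by omitting one $v_i$ and replacing $M$ by the saturation of the span of the others.

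We have $M_\Q=P\oplus v_0(D^h)$. So there is a unique linear map $\rho:M_\Q\to D^h$ with $\rho v_i=\mathrm{id}$ for all $i$. Let $t$ be a positive integer with $t\rho(M)\subset R^h$. Extend the form on $M$ to $R^h\oplus M$ by
$$w^*w=-1,\qquad \langle w(x),y\rangle=-t\cdot{}^t\bar x\,\rho(y)\qquad(x\in R^h,\ y\in M),$$
where $w$ is the inclusion of $R^h$. The differences of $w,v_0,\dots,v_r$ span $P\oplus(w-v_0)(D^h)$. The pairing between these two summands does not depend on $t$, while
$$(w-v_0)^*(w-v_0)=(2t-1)+v_0^*v_0.$$
So for large $t$ this subspace is positive definite. It is complementary to the negative definite subspace $w(D^h)$. Hence $R^h\oplus M$ is a lattice of index $h$, and $(R^h\oplus M;w,v_0,\dots,v_r)$ is a simplex.

On a finite simplicial subset we can use the same $t$ for all simplices. By the uniqueness of $\rho$, the construction then commutes with faces and degeneracies. It extends the inclusion of the subset over its cone, which proves the lemma.
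\end{proof}

Let $\Sp(h)$ be the compact group of isometries of $\HH^h$. The space of negative definite subspaces of dimension $h$ in $R^{\infty,h}\otimes\RR$ is an increasing union of symmetric spaces of noncompact type, so it is contractible. Its tautological bundle therefore defines a map $\nu_h:BG_h\to B\Sp(h)$.

\begin{prop}\label{fibration} The inclusion $\Gamma_\infty\subset G_h$ induces a homology isomorphism from $B\Gamma_\infty$ to the homotopy fiber of $\nu_h$.
\end{prop}
\begin{proof}
The homotopy fiber is the frame bundle of the tautological bundle, which is the Borel construction $EG\times_G\mc F$. By \ref{approx} we may replace $\mc F$ by $|S_\bullet|$. This gives a spectral sequence
$$E^2_{r,q}=H_r(G\backslash S_\bullet,\mc H_q)\Longrightarrow H_{r+q}(EG\times_G\mc F),$$
where $\mc H_q$ assigns to an orbit the $q$-th homology of its stabilizer. By \ref{stabilizers}, $\mc H_q$ is a local system. By \ref{orbits} it is constant, and $E^2_{r,q}=0$ for $r>0$. So the abutment is the homology of the stabilizer of any vertex. The standard frame of $R^{0,h}$ has stabilizer $\Gamma_\infty$.
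\end{proof}

\section{Proof of \ref{thm1}}

\begin{pg}
If $g\geq3i+4$, then $g\geq 3$ and $i<\lfloor g/2\rfloor$. So \ref{thm2} and \ref{stability} give
\begin{equation}\label{stablevalue}
H^i(\mls A_{g,k},\Lambda)\simeq H^i(\Gamma_g,\Lambda)\simeq H^i(\Gamma_\infty,\Lambda),
\end{equation}
compatibly with cup products and with stabilization. This proves (\ref{thm1} (i)).

Let $\GW(R)$ be the connective spectrum obtained by group completing the groupoid of unimodular lattices under orthogonal sum. Let $ksp$ be connective quaternionic topological $K$-theory, so that $\Omega_0^\infty ksp=B\Sp(\infty)$. The positive and negative parts of $M_\RR$, which are defined up to contractible choice, give maps of spectra
$$\nu_+,\nu_-:\GW(R)\to ksp.$$
Let $\Phi$ be the homotopy fiber of $\nu_-:\Omega^\infty_0\GW(R)\to B\Sp(\infty)$. It is a connected infinite loop space.
\end{pg}

\begin{prop}\label{fiber} For every $p$ there is a homology isomorphism $B\Gamma_\infty\to\Phi$. Hence $H^i(\mls A_{g,k},\Lambda)\simeq H^i(\Phi,\Lambda)$ for $g\geq3i+4$.
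\end{prop}
\begin{proof}
Put $G_\infty=\bigcup_hG_h$. The maps of \ref{fibration} are compatible with adding a negative basis vector. In the limit they give a homology isomorphism from $B\Gamma_\infty$ to the homotopy fiber of $BG_\infty\to B\Sp(\infty)$. The lattices $R^{a,a}$ are cofinal by \ref{witt} (i), so $BG_\infty\to\Omega_0^\infty\GW(R)$ is a homology isomorphism by the group completion theorem. It is a map over the simply connected space $B\Sp(\infty)$, and therefore induces a homology isomorphism on homotopy fibers.
\end{proof}

Write a prime for localization away from $2$, and a superscript $+$ for the part fixed by duality. Let $f:\GW(R)\to K(R)$ be the map forgetting the form, and put $\sigma=\nu_+-\nu_-$.

\begin{lem}\label{karoubi} For $i>0$ the map $(f,\sigma):\GW_i(R)'\to K_i(R)'^{\,+}\times\pi_i(ksp)'$ is bijective.
\end{lem}
\begin{proof}
For any ring with involution there is a natural decomposition
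$$\GW_i(R)'=K_i(R)'^{\,+}\oplus L_i(R)'.$$
The first summand is the image of the hyperbolic map, and $f$ carries it isomorphically onto $K_i(R)'^{\,+}$. The second is the kernel of $f$, and is the localization of the $4$-periodic $L$-group of $R$. This is due to Karoubi \cite{Karoubi}; for rings in which $2$ is not invertible see \cite{CDH, HS}. On a hyperbolic lattice the automorphism $(1,-1)$ reverses the sign of the form, so $\sigma$ vanishes on the first summand. It remains to show that $\sigma:L_i(R)'\to\pi_i(ksp)'$ is bijective.

Inverting the nonzero integers changes the $L$-groups only by $2$-primary torsion \cite[\S3.6]{Ranicki}, so $L_i(R)'=L_i(D)'$. The groups $L_i(D)$ vanish for odd $i$. For $i\equiv0\pmod 4$, the group $L_i(D)$ is the Witt group of hermitian forms, which is $\Z$ by \ref{conventions} (a). For $i\equiv2\pmod4$ it is generated by the skew-hermitian forms $\langle z\rangle$, with $z$ a nonzero pure quaternion. If $w\neq 0$ is pure and anticommutes with $z$, then $\bar wzw=w^2z$, so $\langle1,-w^2\rangle$ kills $\langle z\rangle$. Since $-w^2$ is a positive rational number, $4\langle1,-w^2\rangle=8$ in the Witt ring of $\Q$. So this group is killed by $8$.

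Thus both $L_i(R)'$ and $\pi_i(ksp)'$ vanish unless $4$ divides $i$. When it does, the maps $L_i(R)'\to L_i(\HH)'\leftarrow L_i(\RR)'$ and $\pi_i(ko)'\to\pi_i(ksp)'$ are bijective. By naturality we are reduced to the bijectivity of $\sigma:L_i(\RR)'\to\pi_i(ko)'$. This is Karoubi's comparison of algebraic and topological Witt groups \cite{Karoubi} (compare \cite[\S3]{FGV}).
\end{proof}

\begin{lem}\label{azumaya} For odd $p$ and $i>0$, the map $K_i(\Z)_{(p)}^+\to K_i(R)_{(p)}^+$ is bijective.
\end{lem}
\begin{proof}
The ring $R$ is an Azumaya algebra over $\Z[1/p]$, free of rank $4$. So $R\otimes R\simeq R^4$ as bimodules. Hence extension and restriction of scalars compose to multiplication by $4$ in both orders, and $K_i(\Z[1/p])'\to K_i(R)'$ is bijective. This map commutes with duality.

The groups $K_i(\F_p)$ for $i>0$ are finite of order prime to $p$ \cite{Quillen}. By the localization sequence, $K_i(\Z)_{(p)}\to K_i(\Z[1/p])_{(p)}$ is therefore bijective for $i\geq2$. For $i=1$ duality acts on both groups by inversion, so the fixed parts are zero.
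\end{proof}

\begin{pg}
Now let $p$ be odd. If $\tau:K(R)\to ksp$ is induced by $M\mapsto M_\RR$, then $2\nu_-=\tau f-\sigma$. By \ref{karoubi}, for $i>0$ the map $\nu_-:\GW_i(R)'\to\pi_i(ksp)'$ is surjective, and $f$ carries its kernel $\pi_i(\Phi)'$ isomorphically onto $K_i(R)'^{\,+}$. Together with \ref{azumaya}, this shows that the maps of connected infinite loop spaces
$$\Phi\longrightarrow\Omega_0^\infty K(R)^+\longleftarrow\mc K$$
are isomorphisms on $p$-local homotopy groups. They are therefore isomorphisms on cohomology with coefficients in $\Lambda$. In view of \ref{fiber}, this proves (\ref{thm1} (ii)). \qed
\end{pg}

\begin{pg}{\bf Proof of \ref{cor1}.}
By the von Staudt--Clausen theorem, $p$ divides the denominator of $\zeta(1-2j)$ exactly when $p-1$ divides $2j$. The first such $j$ has $4j-1=2p-3$. By Kummer's criterion and congruences, $p$ divides some numerator exactly when $p$ is irregular, and then it does so for some $2j\leq p-3$. By \ref{homotopy}, the first nonzero $p$-local homotopy group of $\mc K$ is thus a finite group in degree $d(p)$, and $d(p)\leq 2p-8$ for irregular $p$. Statement (i) follows from \ref{thm1} and the Hurewicz theorem.

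For (ii), choose a prime $\ell$ generating $(\Z/(p^2))^*$. The reduction map $K_{4j-1}(\Z)_{(p)}\to K_{4j-1}(\F_\ell)_{(p)}$ is bijective for all $j\geq 1$ \cite[VI.2, VI.10]{Weibel}. Since $p$ is regular, the other $p$-local homotopy groups of $\mc K$ vanish, as do those of $\Omega_0^\infty K(\F_\ell)$. So $\mc K$ has the mod $p$ cohomology of $\GL_\infty(\F_\ell)$. By \cite{Quillen}, this is a polynomial algebra on generators of degrees $2j(p-1)$ tensored with an exterior algebra on generators of degrees $2j(p-1)-1$, for $j\geq1$.

For (iii), the spaces $H^q(\mls A_{g,k},\mls O)$ with $q<g-1$ are finite dimensional, by \ref{inputs} (c) and the Hochschild--Serre spectral sequence for $X\to\mls A_{g,k}$. On a finite dimensional $k$-vector space with a $p$-linear endomorphism $F$, the map $F-1$ is surjective, and the largest subspace on which $F$ is bijective is $\ker(F-1)\otimes_{\F_p}k$. The Artin--Schreier sequence therefore identifies this subspace of $H^i(\mls A_{g,k},\mls O)$ with $H^i(\mls A_{g,k},\F_p)\otimes k$, which is $H^i(\mc K,k)$ by \ref{thm1}. \qed
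\end{pg}

\end{document}
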